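# The transmission law for NLS solitons in a dilute medium of random impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a soliton of the focusing cubic Schrödinger equation that crosses about $\varepsilon^{-2}$ repulsive point impurities of strength $\varepsilon$. In the limit of low concentration, followed by $\varepsilon\to0$, we prove that its amplitude and velocity obey the closed equations predicted by Kivshar, Gredeskul, Sánchez and Vázquez in 1990. Nothing is assumed about the emitted radiation, whose mass is of order one. The main tool is a positive phase space density built from the Lax pair.

## 1. Introduction

We consider the equation
$$iu_t+u_{xx}+2|u|^2u=\varepsilon\sum_{j=1}^n\delta(x-x_j)\,u,\qquad x\in\mathbb R, \tag{1.1}$$
where $\varepsilon>0$ is small and the points $x_j$ have a large mean spacing $D$. A linear wave in such a random medium is localized after about $\varepsilon^{-2}$ impurities. The question is what happens to a soliton over the same distance.

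Kivshar, Gredeskul, Sánchez and Vázquez [15] computed the loss at one impurity by formal perturbation theory (see [16]) and treated successive collisions as independent. They obtained two ordinary differential equations, according to which light solitons decay exponentially while heavy solitons are transmitted. Bronski [2] and Garnier [8] derived analogous laws for other random media, the latter under an adiabatic hypothesis on the radiation. The unproved point is that the radiation, which is reflected many times, does not act back on the soliton. This effect is explicitly neglected in [10], for instance.

The rigorous results known to us concern one obstacle or a slowly varying medium. For instance, Holmer, Marzuola and Zworski [12] treated fast solitons, and Holmer and Zworski [13] slow ones, at one impurity and on finite time intervals. Deift and Park [5] obtained asymptotics for even data. Cuccagna and Maeda [3] studied a weak interaction with one potential in three dimensions. Abou Salem and Sulem [1] considered slowly varying random potentials, in which the soliton moves as a classical particle.

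Our aim is to prove the law of [15] in the dilute setting in which it was proposed. More precisely, for Poisson impurities, small $\varepsilon$ and then large $D$, we show that with high probability
$$\|u(t)-Q_{\bar\zeta(\varepsilon^2X(t)/D),X(t),\theta(t)}\|_{\infty}\le C\varepsilon^{1/2}$$
throughout the crossing. Here $Q$ is a soliton centered at $X(t)$, and $\bar\zeta$ solves the averaged equation (2.2). The main difficulty is to prove that the radiation can neither refocus nor form new solitons.

Section 2 states the results and Section 3 treats the Lax pair. Section 4 solves the problem with one impurity. Section 5 studies the transport of the radiation, and Section 6 derives the transmission law. The appendix contains the a priori estimates.

The constants $c,C>0$ may vary, and $a\lesssim b$ means $a\le Cb$. In Sections 3 and 4 they depend only on a compact set of soliton parameters. They never depend on $D$.

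## 2. Notations and main results

### 2.1. Notation and assumptions

Let $\mathcal Q=\{\zeta=k+i\kappa:k,\kappa>0\}$ and
$$Q_{\zeta,X,\theta}(x)=\kappa\operatorname{sech}(\kappa(x-X))e^{ik(x-X)+i\theta},\qquad d(u,\zeta)=\inf_{X,\theta}\|u-Q_{\zeta,X,\theta}\|_\infty .$$
The function $Q^\zeta(t)=Q_{\zeta,2kt,|\zeta|^2t}$ solves the free equation, that is, (1.1) with $\varepsilon=0$.

Put $M(u)=\int|u|^2$ and $E_0(u)=\int(|u_x|^2-|u|^4)$. A soliton has mass $2\kappa$ and energy $e(\zeta)=2\kappa k^2-\frac23\kappa^3$. Equation (1.1) is globally well posed in $H^1$ and conserves $M$ and $E_0+\varepsilon\sum|u(x_j)|^2$. All solutions below are therefore bounded in $H^1$.

**Assumption A.** We have $x_j=Dy_j$ with $0<y_1<\dots<y_n$, and $u(0)=Q_{\zeta_0,0,0}$ with $\zeta_0\in\mathcal Q$. The slab ends at $x_{n+1}=Dy_{n+1}>x_n$, where there is no impurity.

Define the emission spectrum
$$N_\zeta(q)=\frac{\pi\big((q-k)^2+\kappa^2\big)^2}{128k^6}\operatorname{sech}^2\frac{\pi(q^2-k^2+\kappa^2)}{4k\kappa}. \tag{2.1}$$
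The averaged equation $d\zeta/dl=F(\zeta)$ is
$$\frac{d\kappa}{dl}=-\frac12\int N_\zeta\,dq,\qquad \frac{dk}{dl}=-\frac1{4k\kappa}\int(q^2-k^2+\kappa^2)N_\zeta\,dq. \tag{2.2}$$
Equivalently, $(2\kappa)'=-\int N_\zeta$ and $e(\zeta)'=-\int q^2N_\zeta$.

We suppress sequence indices and pass to subsequences freely. A sequence $r$ bounded in $H^1$ has a *Wigner measure* $\mu$ at scale $\ell\to\infty$ (see [9]), defined by
$$\int a(y)|f(k)|^2\,d\mu=\lim\int a(x/\ell)\,|f(-i\partial_x)r|^2dx,\qquad a\in C_c,\ f\in C_b.$$
The *concentrated mass* of a sequence $u$ is
$$\mathfrak c(u)=\lim_{R\to\infty}\limsup\ \sup_{I,I'}\int_{I\cup I'}|u|^2,$$
where $I,I'$ range over intervals of length $R$.

### 2.2. Main results

Fix a compact set $\mathcal K\subset\mathcal Q$.

**Theorem 2.1 (One impurity).** *There are $\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$ and $\zeta\in\mathcal K$. Equation (1.1) with a single impurity at $0$ has a unique solution $U_\zeta$ with $\|U_\zeta(t)-Q^\zeta(t)\|_{H^1}\to0$ as $t\to-\infty$. It satisfies $\sup_td(U_\zeta(t),\zeta)\le C\varepsilon^{1/2}$. Moreover, there is $S_\varepsilon(\zeta)\in\mathcal Q$ such that*
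$$\lim_{t\to+\infty}d(U_\zeta(t),S_\varepsilon(\zeta))=0,\qquad |S_\varepsilon(\zeta)-\zeta-\varepsilon^2F(\zeta)|\le C\varepsilon^{5/2}. \tag{2.3}$$

**Theorem 2.2 (Independence of the collisions).** *Suppose that Assumption A holds, $\varepsilon\le\varepsilon_0$, and $\zeta_j:=S_\varepsilon^j(\zeta_0)\in\mathcal K$ for $0\le j\le n$. For large $D$ there are $C^1$ functions $X,\theta$ on an interval $[0,T_D]$, with $X$ increasing from $0$ to $x_{n+1}$, such that*
$$\|u(t)-Q_{\zeta_{j(t)},X(t),\theta(t)}\|_\infty\le C\varepsilon^{1/2},\qquad j(t)=\#\{i:x_i<X(t)\}.$$
*Here $C$ depends only on $\mathcal K$. As $D\to\infty$, the left side tends to zero along any times at which the distance from $X(t)$ to the impurities tends to infinity.*

**Theorem 2.3 (Transmission law).** *Let $\bar\zeta:[0,L]\to\mathcal Q$ solve (2.2) with $\bar\zeta(0)=\zeta_0$. In Assumption A, let $y_1,\dots,y_n$ be the points of a unit rate Poisson process in $(0,L\varepsilon^{-2})$, and let $y_{n+1}=L\varepsilon^{-2}$. If $\varepsilon$ is small, then with probability at least $1-L\varepsilon$, for all sufficiently large $D$,*
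$$\sup_{0\le t\le T_D}\|u(t)-Q_{\bar\zeta(\varepsilon^2X(t)/D),X(t),\theta(t)}\|_\infty\le C_{\zeta_0,L}\,\varepsilon^{1/2}.$$
*Every $L$ is allowed in the following two cases.*

1. *If $\kappa_0>\sqrt3k_0$, then $\bar\kappa(l)^3\ge\kappa_0^3-3\kappa_0k_0^2$ for all $l$.*
2. *If $\kappa_0/k_0$ is small enough, then $\bar k(l)\to k_\infty>0$ and $l^{-1}\log\bar\kappa(l)\to-1/(4k_\infty^2)$.*

**Remark 2.4.** Thus a heavy soliton keeps a fixed fraction of its mass over any number of localization lengths, while a light one decays exponentially. This is the dichotomy of [15]. The supremum norm cannot be replaced by the $L^2$ norm, since the radiation has mass of order one. We obtain no explicit threshold for $D$. Attractive impurities, and the dense media of [8], are not covered.

### 2.3. Idea of proof

**Step 1 (One collision).** We follow the soliton through an eigenvalue of the Lax operator. Two Darboux transformations on a half-line remove it, and what remains is a small solution that disperses.

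**Step 2 (Transport).** The Lax pair gives a positive density in $(x,k)$ that is transported along straight lines, even for large solutions. At an impurity it conserves $|k|$, except at countably many macroscopic times. Radiation whose rays do not focus gives no weight to these times, and it keeps this property after reflection.

**Step 3 (Mass count).** Such radiation accounts for all the mass outside the soliton. Hence each impurity is hit by a pure soliton.

## 3. The Lax pair

### 3.1. Riccati equations and the Darboux transformation

For $\zeta=k+i\kappa\in\mathbb C$, the free equation is the compatibility condition of
$$\varphi_x=\begin{pmatrix}-i\zeta/2&\bar u\\-u&i\zeta/2\end{pmatrix}\varphi,\qquad 
\varphi_t=\begin{pmatrix}i\zeta^2/2-i|u|^2&-\zeta\bar u-i\bar u_x\\ \zeta u-iu_x&-i\zeta^2/2+i|u|^2\end{pmatrix}\varphi . \tag{3.1}$$
By Lemma 7.1(i) and mollification, both equations can be solved simultaneously in any closed strip with no impurity in its interior. On the boundary one uses the one-sided trace of $u_x$.

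Put
$$h=\frac{|\varphi_1|^2-|\varphi_2|^2}{|\varphi|^2},\qquad p=\frac{2\varphi_2\bar\varphi_1}{|\varphi|^2},\qquad m=\frac{\varphi_2}{\varphi_1},\qquad \rho=1-h=\frac{2|m|^2}{1+|m|^2}.$$
Then $h^2+|p|^2=1$ and $|p|^2\le2\rho$. Direct computation gives
$$(\log|\varphi|^2)_x=\kappa h,\qquad(\log|\varphi|^2)_t=\kappa\big(-2kh+2\operatorname{Im}\bar up\big), \tag{3.2}$$
$$h_x=\kappa(1-h^2)+2\operatorname{Re}\bar up,\qquad p_x=(ik-\kappa h)p-2hu, \tag{3.3}$$
$$m_x=i\zeta m-u-\bar um^2,\qquad m_t=-i\zeta^2m+\zeta u-iu_x+2i|u|^2m+(\zeta\bar u+i\bar u_x)m^2. \tag{3.4}$$

We use the classical Darboux transformation (see [21]). If $\varphi$ solves (3.1), then $w=u+\kappa p$ solves the free equation, and $\varphi/|\varphi|^2$ solves (3.1) for $(w,\bar\zeta)$. The equation in $x$ alone gives
$$|w|^2=|u|^2+\kappa h_x,\qquad m_x=i\bar\zeta m-w-\bar wm^2. \tag{3.5}$$

**Lemma 3.1.** *Let $m'=-\gamma m+g+g_1$ on $[0,\tau_*)$, where $\operatorname{Re}\gamma>0$, $|g|\lesssim v$ and $|g_1|\lesssim v|m|^2+v^2|m|$. Suppose that $|m(0)|\le\delta$ and that $\|v\|_{L^2(I)}\le\delta$ on unit intervals $I$, with $\delta$ small. Put $m_{\rm lin}(\tau)=\int_0^\tau e^{-\gamma(\tau-s)}g(s)ds$. Then, with constants locally uniform in $\gamma$,*
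$$|m(\tau)|\lesssim e^{-c\tau}|m(0)|+\int_0^\tau e^{-c(\tau-s)}v(s)ds,\qquad \|m-m_{\rm lin}\|_2\lesssim\delta^2\|v\|_2+|m(0)|.$$

*Proof.* While $|m|\le1$ we have $|g_1|\lesssim(v+v^2)|m|$. Gronwall's inequality gives the first bound, so $|m|\lesssim\delta$ throughout. Hence $\|g_1\|_{L^1(I)}\lesssim\delta^2\sup_I|m|$. The second bound follows from Duhamel's formula and Young's inequality for sequences. ∎

On a half-line where $u$ is small, the lemma applies to the solution that decays at infinity, with $m$ or $1/m$ as the unknown.

### 3.2. The eigenvalue near a soliton

**Lemma 3.2.** *There is $\delta_0>0$ with the following properties. Let $u$ be bounded in $H^1$, with $\|u-Q_{\zeta',X,\theta}\|_\infty\le\delta_0$ and $\zeta'\in\mathcal K$.*

*(i) The first equation in (3.1) has a unique eigenvalue $\zeta(u)=k(u)+i\kappa(u)$ near $\zeta'$. It is a smooth function of $u\in L^\infty$, with bounded derivatives. The normalized eigenfunction satisfies $|\varphi|^2\lesssim e^{-0.9\kappa(u)|x-X|}$, and*
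$$i\,d\zeta[f]\int\varphi_1\varphi_2=\int(f\varphi_1^2+\bar f\varphi_2^2). \tag{3.6}$$

*(ii) Let $w=u+\kappa(u)p$ be formed with this eigenfunction. Then $\|w\|_2^2=M(u)-2\kappa(u)$. There is a soliton $Q[u]$ with parameter $\zeta(u)$ such that*
$$|u-Q[u]|\lesssim|w|+e^{-c|\cdot|}*|w|.$$
*In particular, $d(u,\zeta(u))\lesssim\|w\|_\infty\lesssim(M(u)-2\kappa(u))^{1/4}$.*

*(iii) If a sequence of such functions satisfies $\mathfrak c(u)\le2\lim\kappa(u)+\beta$, then $\limsup d(u,\zeta(u))\lesssim\beta^{1/4}$.*

*Proof.* (i) For a soliton the eigenvalue is isolated and algebraically simple, and $|\varphi|^2$ is a multiple of $\operatorname{sech}(\kappa'(x-X))$. Apply bounded perturbation theory in $L^2$, and in the space with weight $e^{0.46\kappa'|x-X|}$. Formula (3.6) follows by integrating $\partial_x\det(\varphi,d\varphi[f])$.

(ii) By Lemma 3.1, $p\in H^1$ and $h\to\mp1$ at $\pm\infty$. Integrating (3.5) gives the mass identity.

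The function $w$ is uniformly small. Near $X$ this follows from (i), since $w=0$ for a soliton. Elsewhere it follows from Lemma 3.1. Choose $X'$ with $h(X')=0$. By (3.5), on $x\le X'$ we have $|m|\le1$ and
$$|m-m(X')e^{i\bar\zeta(x-X')}|\le2e^{-\kappa|\cdot|}*|w|.$$
The same argument applies to $1/m$ on $x\ge X'$. Hence $-\kappa p$ differs from a soliton centered at $X'$ by $O(e^{-\kappa|\cdot|}*|w|)$. Finally, $\|w\|_\infty^2\le\|w\|_2\|w_x\|_2$.

(iii) Translate so that $X=0$, and let $u_\infty$ be a locally uniform limit. By (3.6), $\zeta(u)\to\zeta(u_\infty)$. If $\|u-u_\infty\|_\infty\to a$, the $H^1$ bound gives mass at least $ca^4$ on a unit interval that escapes to infinity. Thus $M(u_\infty)-2\kappa(u_\infty)+ca^4\le\beta$. Now apply (ii) to $u_\infty$. ∎

**Lemma 3.3.** *Let $u$ solve (1.1), with impurities at least one unit apart, and satisfy the hypothesis of Lemma 3.2 on a time interval. Write $\zeta=\zeta(u(t))$ and $d=d(u(t),\zeta)$. There are $C^1$ functions $X,\theta$ with $\|u-Q_{\zeta,X,\theta}\|_\infty\lesssim d$ and*
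$$|\dot\zeta|\lesssim\varepsilon\sum_je^{-0.9\kappa|X-x_j|},\qquad|\dot X-2k|+\big|\dot\theta-|\zeta|^2\big|\lesssim d+\varepsilon\sum_je^{-c|X-x_j|}. \tag{3.7}$$

*Proof.* We have $u\in C^1_tH^{-1}$, and the gradient in (3.6) belongs to $H^1$. The free flow is isospectral, so only the impurities contribute to $\dot\zeta$.

Choose $X,\theta$ so that $u-Q_{\zeta,X,\theta}$ is orthogonal to $\partial_XQ$ and $\partial_\theta Q$ in real $L^2$, and differentiate these two conditions. After integration by parts, the remainder is paired only with exponentially decaying functions. This gives the second bound. ∎

We take $\delta_0$ and $\varepsilon_0$ so small that (3.7) gives $c\le\dot X\le C$.

## 4. Scattering by one impurity

In this section there is one impurity, at $0$. Write $Q=Q^\zeta$ and $T=A\log(1/\varepsilon)$, where $A$ is a large constant. Let $u_1$ solve the linearization of the free equation about $Q$, with right side $\delta(x)Q$ and zero data at $t=-\infty$.

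**Lemma 4.1.** *There is a solution $U=U_\zeta$ with $\|U-Q\|_{H^1}\lesssim\varepsilon e^{ct}$ for $t\le0$, and*
$$\|u_1\|_{H^1}+\|xU\|_2\lesssim 1+t\quad(t\ge0),\qquad\|U-Q-\varepsilon u_1\|_{H^1}\lesssim\varepsilon^2T^4\quad(t\le T). \tag{4.1}$$
*Conversely, let $\tilde U$ be an $H^1$ solution with $M(\tilde U)\le2\kappa$, $d(\tilde U(t),\zeta)\le\delta_0$ for $t\le0$, and $\zeta(\tilde U(t))\to\zeta$ as $t\to-\infty$. Then $\tilde U=U$ up to a time shift and a constant phase.*

*Proof.* By Weinstein [22], the linearized propagator $P(t,s)$ has norm $O(1+|t-s|)$ on $H^1$. It is symplectic, so the same bound holds on $H^{-1}$, and by interpolation on $L^2$.

For $i\in\mathbb Z$ put $r_i=U(i)-Q(i)$. By Lemma 7.1(ii), in both $H^1$ and $L^2$,
$$r_{i+1}=P(i+1,i)r_i+\varepsilon f_i+O\big(\|r_i\|^2+\varepsilon\|r_i\|+\varepsilon^2e^{-c|i|}\big),\qquad\|f_i\|\lesssim e^{-c|i|}.$$
The remainder has Lipschitz constant $O(\varepsilon+\|r_i\|)$. Sum this relation from $-\infty$. For any fixed small $c'>0$ and small $\varepsilon$, we get a contraction in the norm $\sup_{i\le0}e^{c'|i|}\|r_i\|$. This constructs $U$, and continuing the sum up to $T$ gives the expansion. The same contraction on $i\le-i_0$, with $i_0$ large, gives uniqueness among solutions with $\|U-Q\|_2=O(e^{c't})$.

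For $t\le0$ let $\omega=\min\{R,(|x|-3k|t|)_+\}$. The local mass identity gives
$$\frac d{dt}\|\omega U\|_2\lesssim\|U\|_{H^1(|x|>3k|t|)}\lesssim e^{ct}.$$
Letting $R\to\infty$ we get $\|xU(0)\|_2\lesssim1$, and hence $\|xU(t)\|_2\lesssim1+t$. In the same way $xu_1\in L^2$.

For the converse, (3.7) gives $\zeta(\tilde U(t))-\zeta=O(e^{ct})$. By Lemma 3.2(ii), the distance from $\tilde U(t)$ to the solitons with parameter $\zeta$ is $O(e^{ct})$ in $L^2\cap L^\infty$. By (3.7) again, $X-2kt$ and $\theta-|\zeta|^2t$ converge exponentially. The rates depend only on $\mathcal K$, so the uniqueness above applies. ∎

**Lemma 4.2.** *The limit $S_\varepsilon(\zeta)=\zeta_+=k_++i\kappa_+$ of $\zeta(U(t))$ as $t\to\infty$ exists and satisfies the expansion in (2.3). For $t\ge T$ we have $M(U)-2\kappa(U(t))\lesssim\varepsilon^2$ and $d(U(t),\zeta)\lesssim\varepsilon^{1/2}$.*

*Proof.* The functionals
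$$R_0(u)=M(u)-2\kappa(u),\qquad R_1(u)=E_0(u)-e(\zeta(u))$$
are smooth near the solitons in $H^1$. For a Schwartz function with scattering coefficients $a,b$, one simple eigenvalue and no real zero of $a$, the trace formulas [6] read
$$R_i=-\frac1{2\pi}\int q^{2i}\log(1-|b(q)|^2)\,dq,\qquad i=0,1.$$

For the soliton, $b=0$. With $z=\kappa(x-2kt)$ and $\eta=q-k$, its Jost solution at real $q$ is
$$\varphi=\frac{e^{-i(qx-q^2t)/2}}{\eta+i\kappa}\binom{\eta-i\kappa\tanh z}{-iQ}.$$
Up to a unimodular factor, the variation of $b$ in a direction $f$ is $I[f]=\int(f\varphi_1^2+\bar f\varphi_2^2)dx$. Hence
$$R_i(Q+f)=\frac1{2\pi}\int q^{2i}|I[f]|^2dq+O(\|f\|_{H^1}^3). \tag{4.2}$$
The quadratic term is identified first for Schwartz $f$, and then on $H^1\cap L^1$ by density.

The homogeneous linearized flow conserves $I$. Therefore $\frac d{dt}I[u_1]=-i(Q\varphi_1^2-\bar Q\varphi_2^2)(t,0)$. With $\Omega=(q^2-k^2+\kappa^2)/(2k\kappa)$, we obtain
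$$\begin{aligned}|I[u_1](+\infty)|&=\frac1{2k(\eta^2+\kappa^2)}\left|\int e^{-i\Omega z}\operatorname{sech}z\,\big[\eta^2-2i\kappa\eta\tanh z+\kappa^2(2\operatorname{sech}^2z-1)\big]dz\right|\\&=\frac{\pi(\eta-\kappa\Omega)^2}{2k(\eta^2+\kappa^2)}\operatorname{sech}\frac{\pi\Omega}2=\sqrt{2\pi N_\zeta(q)},\end{aligned}$$
because $\kappa\Omega-\eta=(\eta^2+\kappa^2)/(2k)$. One integration by parts shows that the times $t>T$ contribute $O(e^{-cT}/(1+q^2))$.

By conservation, $M(U)=2\kappa$ and $E_0(U(T))=e(\zeta)-\varepsilon|U(T,0)|^2$, where $|U(T,0)|\lesssim\varepsilon T$. Thus (4.1) and (4.2) give
$$\zeta(U(T))=\zeta+\varepsilon^2F(\zeta)+O(\varepsilon^3T^5).$$

For $t\ge T$, as long as $d(U,\zeta)\le\delta_0$, (3.7) shows that the eigenvalue has total variation $O(\varepsilon^4)$. Lemma 3.2(ii) then gives $d(U,\zeta)\lesssim\varepsilon^{1/2}$. So this alternative persists for all time. ∎

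**Proposition 4.3.** *Let $r(t)=U(t)-Q[U(t)]$. Then $\|r(t)\|_\infty\to0$ as $t\to\infty$. Along any sequence $t\to\infty$, the Wigner measure of $r(t)$ at scale $t$ has mass $2\kappa-2\kappa_+$, has no atoms, and is carried by $\{y=2k\}$.*

*Proof.* **Step 1 (Removing the soliton).** Let $t\ge T$, and let $X$ be the center of $Q[U(t)]$. By (3.7), $X=2k_+t(1+O(\varepsilon^{1/2}))$ and $|\zeta(U(t))-\zeta_+|\lesssim e^{-0.8\kappa_+X}$.

On $x>0$ take the solution of (3.1) for $(U,\zeta_+)$ that decays at $+\infty$. By (3.2), decay at one time implies decay at all times. Put $w=U+\kappa_+p$.

We compare $(h,p)$ with the corresponding vector of the eigenfunction. On $x\ge X$ they differ by $O(|\zeta(U(t))-\zeta_+|)$ in $L^2\cap L^\infty$, since the equation for $1/m$ is contractive outside a bounded interval. By (3.3), the difference grows at most like $e^{\kappa_+(X-x)}$ for $x<X$. So on $x\ge k_+t-1$, the function $w$ is within $O(e^{-ct})$ of the one in Lemma 3.2(ii). On this half-line, $\|w\|_2\lesssim\varepsilon$ and $\|w\|_\infty\lesssim\varepsilon^{1/2}$.

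Next take the solution of (3.1) for $(w,\bar\zeta_+)$ that decays at $+\infty$, with variables $\tilde m,\tilde p$. By Lemma 3.1, $|\tilde p(x)|\lesssim\int_x^\infty e^{-c(x'-x)}|w(x')|dx'$ on the same half-line. The function
$$w-\kappa_+\tilde p=U+g,\qquad g=\kappa_+(p-\tilde p),$$
solves the free equation on $x>0$. On $[k_+t-1,X]$, both $m$ and $\tilde m$ are bounded by $2$ and solve the Riccati equation (3.5). Hence
$$|g|\lesssim|m-\tilde m|\lesssim e^{-c(X-x)}\quad\text{on }[k_+t-1,X]. \tag{4.3}$$
Differentiating that equation shows that $g=O(e^{-ct})$ in $H^2(k_+t-1,k_+t)$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Then
$$W=U+\chi(x-k_+t)g$$
solves the equation with the impurity, up to an error supported in $[k_+t-1,k_+t]$ and of size $O(e^{-ct})$ in $H^1$. Moreover $\|W\|_2\lesssim\varepsilon$ and $\|W\|_{H^1}\lesssim1$. By (4.1) and the convolution bounds for $p$ and $\tilde p$, we also have $\|xW(T)\|_2\lesssim T^2$.

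**Step 2 (Decay of $W$).** Solve the exact equation backward from the datum $W(T')$ at a time $T'>T$. This solution and $W$ are $O(\varepsilon^{1/2})$ in $L^\infty$. So Gronwall's inequality for their difference has rate $O(\varepsilon^{1/2})$, first in $H^1$ and then in $L^2(x^2dx)$. Letting $T'\to\infty$, we get an exact solution $W^\sharp$ with
$$\|W-W^\sharp\|_{H^1}+\|x(W-W^\sharp)\|_2\lesssim e^{-ct}.$$

The function $\varepsilon^{-1}W^\sharp(T+t/\varepsilon^2,x/\varepsilon)$ solves the equation with an impurity of strength one. Its datum is $O(\varepsilon^{1/2}T^2)$ in $L^2((1+x^2)dx)$. By Lemma 7.3, $\|W(t)\|_\infty\to0$, and the Wigner measures of $W(t)$ at scale $t$ are atomless and carried by $\{y=2k\}$.

**Step 3 (Return to $U$).** By Step 2, $U\to0$ uniformly on $x\le k_+t$. Lemma 3.1 and Step 1 give $\tilde m(k_+t)\to0$. On $x\ge k_+t$, the function $\tilde m$ solves the first equation in (3.4) for $(W,\zeta_+)$. So $\tilde m\to0$ uniformly there, and hence $w\to0$ uniformly there. The function in Lemma 3.2(ii) therefore tends to zero uniformly on $\mathbb R$, and $\|r\|_\infty\to0$.

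By (4.3), $W-r\to0$ in $L^2(x<X)$. On $x>X$, Lemma 3.1 allows us to linearize (3.3) in both Darboux transformations. This gives $W-\mathcal F^2r\to0$ in $L^2(x>X)$, where
$$\mathcal F=\frac{\partial_x-ik_++\kappa_+}{\partial_x-ik_+-\kappa_+}$$
is a unimodular Fourier multiplier. Since $r$ and $W$ tend to zero uniformly, their Wigner measures are additive under cutting at $X$. So they have the same Wigner measure. Finally, $\|r\|_2^2\to2\kappa-2\kappa_+$, and no mass escapes at scale $t$, by (4.1). ∎

**Proof of Theorem 2.1.** Combine Lemmas 4.1 and 4.2 with Proposition 4.3. ∎

## 5. Transport of the radiation

Consider a sequence of solutions on $[0,t_1]$, bounded in $H^1$, and a scale $\ell\to\infty$ with $t_1/\ell\to s_1\in(0,\infty)$. Suppose that each $x_j/\ell$ converges in $[-\infty,\infty]$, that the finite limits are distinct, and that
$$\int_0^{t_1}(|u|^2+|u_x|^2)(t,x_j\pm)\,dt\le C. \tag{5.1}$$
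By averaging, (5.1) also holds at two artificial end points whose rescaled positions tend slowly to $\pm\infty$. These points and the impurities between them bound finitely many *strips* $[0,t_1]\times[a,b]$.

We identify $(y,k)$ at macroscopic time $s$ with the line $s'\mapsto y+2k(s'-s)$. A *pencil* is the set of lines through one point $(s,y)$ with $s>0$. A measure on lines is *diffuse* if it vanishes on $\{k=0\}$ and on every pencil.

Two pencils share at most one line. Hence every Radon measure $\nu$ on $\{k\ne0\}$ is uniquely the sum of a diffuse part $\nu^d$ and a part carried by countably many pencils. The map $\nu\mapsto\nu^d$ is additive. It commutes with restrictions and with reflections in $y$.

**Proposition 5.1.** *Suppose that $u(0)$ is the sum of a soliton with parameter in a compact subset of $\mathcal Q$ and a remainder $r$ with $\|r\|_\infty\to0$. Suppose that, for each strip, the Wigner measure of $r\mathbf 1_{[a,b]}$ is diffuse and vanishes on the lines that leave the strip at $s=0$. Let $M_0$ be the total mass of these measures. Then the Wigner measure of $u(t_1)$ dominates a diffuse measure of mass at least $M_0$.*

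The proof uses the time part of the Lax pair on the boundary, as in [7], and the superharmonicity of the logarithm of the transmission coefficient, as in [18]. Other microscopic conservation laws for NLS appear in [11, 17].

*Proof.* We test only against functions supported in $K=\{1/R\le|k|\le R\}$, with $R$ arbitrary. We take the limit along the sequence first, and then let $\kappa\to0$.

**Step 1 (A positive density).** Fix a strip. Put $t_c=0$ if $k<0$, and $t_c=t_1$ if $k>0$. Let $\varphi$ solve (3.1) with $\varphi(t_c,a)=(1,0)$, and set
$$\Phi=e^{i(\zeta(x-a)-\zeta^2(t-t_c))/2}\varphi,\qquad\Lambda=-\frac1{2\pi}\log|\Phi|^2.$$
By (3.2),
$$\Lambda_x=\frac{\kappa\rho}{2\pi}\ge0,\qquad\Lambda_t+2k\Lambda_x=-\frac\kappa\pi\operatorname{Im}\bar up. \tag{5.2}$$

Orient horizontal segments to the right, and put $v=|u|$ on them. Orient the two vertical sides away from $t_c$, and put $v=|u|+|u_x|$ on them. Call $\int v^2$ the *size* of a path. With these orientations, both equations (3.4) have the form required in Lemma 3.1. Since $|p|^2\le2\rho$, along a vertical side
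$$\frac{d\Lambda}{d\tau}=\frac\kappa\pi\big(|k|\rho\pm\operatorname{Im}\bar up\big)\ge-\frac{\kappa|u|^2}{2\pi|k|}. \tag{5.3}$$
These formulas hold for every solution of (3.1). So the normalized transfer matrices are bounded on the rectangles
$$\Omega_\pm=\{1/(2R)<\pm k<2Y,\ 0<\kappa<2Y\}.$$

Start from $(1,0)$ along an oriented path of size $\sigma\le C$, made of a vertical segment followed by a horizontal one. Either may be empty. At its end, $\Lambda$ is superharmonic in $\zeta$, and $\Lambda\ge-C_K\sigma$ on $\Omega_\pm$.

Take $Y>R$ large and $\zeta_*=Y(\pm1+i)$. The damping rates in (3.4) are then $Y$ and $2Y^2$. Since $u$ is bounded and (5.1) holds, we get $|m|\lesssim1/Y$ and $\int|m|^2\le C_K\sigma$. Hence $\Lambda(\zeta_*)\le C_K\sigma$.

The harmonic measure of $\zeta_*$ in $\Omega_\pm\cap\{\operatorname{Im}\zeta>\kappa\}$ dominates a multiple of Lebesgue measure on the corresponding half of $K+i\kappa$. The multiple is uniform in $\kappa\le1$. Therefore
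$$\int_K|\Lambda(k+i\kappa)|\,dk\le C_K\sigma,\qquad0<\kappa\le1. \tag{5.4}$$
In particular,
$$\sup_t\int_K\int_a^b\kappa\rho\,dx\,dk\le C_K. \tag{5.5}$$

**Step 2 (Balance in a strip).** On each side of the strip, the measures $d\Lambda\,dk$ have bounded variation by (5.3) and (5.4). Let $\nu^\kappa$ be their limit in macroscopic coordinates, and let $\nu$ be a limit of $\nu^\kappa$ as $\kappa\to0$. By (5.2) and (5.3), $\nu\ge0$.

Regard these as measures on lines. The horizontal sides give $\nu_0$ at $t=0$ and $\nu_1$ at $t=t_1$. The vertical sides give $\nu_{\rm in}$ and $\nu_{\rm out}$, according to whether the line enters or leaves the strip.

For $\psi=\chi((x-2kt)/\ell,k)$ with $\chi\in C_c^\infty(\mathbb R\times K)$, Stokes' formula and (5.2) give
$$\left|\int\!\!\oint\psi\,d\Lambda\,dk\right|\le\frac C\ell\iiint\kappa|u||p|\,dx\,dt\,dk\le C\sqrt\kappa.$$
The last step uses the Cauchy–Schwarz inequality and (5.5). Thus
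$$\nu_1+\nu_{\rm out}=\nu_0+\nu_{\rm in}. \tag{5.6}$$

**Step 3 (Identification away from atoms).** Fix a side, and let $\sigma$ now denote the macroscopic limit of $v^2d\tau$ on it. Let $J=[\tau_1,\tau_2]$ be an interior interval whose ends are not atoms of $\sigma$.

On every bounded interval preceding $\ell\tau_1$, we have $v\to0$ in $L^2$. Over a length $R'$ the normalized transfer matrix therefore tends to $\operatorname{diag}(1,e^{-\gamma R'})$, with $\operatorname{Re}\gamma>0$. Since $\Phi$ is bounded, $\Phi_2(\ell\tau_1)\to0$. Hence
$$\Phi(\ell\tau_2)=\Phi_1(\ell\tau_1)\,\Phi^J+o(1),$$
where $\Phi^J$ is the end value of the solution restarted from $(1,0)$ at $\ell\tau_1$.

By Montel's theorem, these functions converge locally uniformly on $\Omega_\pm$. Their limits do not vanish at $\zeta_*$, so the logarithms of their moduli converge in $L^1(K+i\kappa)$. Thus
$$\Lambda(\ell\tau_2)-\Lambda(\ell\tau_1)=\Lambda^J+o(1)\quad\text{in }L^1(K).$$
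By (5.3) and (5.4), uniformly in $\kappa$,
$$|\nu^\kappa|(J\times K)\le C_K\sigma(J). \tag{5.7}$$

Let $\nu^\kappa_{\rm lin}$ be the limit of $\frac\kappa\pi c_k|m_{\rm lin}|^2d\tau\,dk$. Here $c_k=1$ on horizontal sides and $c_k=2|k|$ on vertical sides. By Plancherel's theorem it also satisfies (5.7).

If $\sigma(J)$ is small, Lemma 3.1 gives
$$\Lambda^J=\frac\kappa\pi\int_{\ell J}\big(c_k|m_{\rm lin}|^2\pm2\operatorname{Im}\bar um_{\rm lin}\big)d\tau+O_{\kappa,K}(\sigma(J)^2)+o(1).$$
The second integrand is present only on vertical sides, and its total variation in $(\tau,k)$ is $O(\sqrt\kappa)$. Remove the finitely many large atoms of $\sigma$, and partition the rest into intervals of small measure. We find that, up to $O(\sqrt\kappa)$, the measure $\nu^\kappa-\nu^\kappa_{\rm lin}$ is carried by the atoms of $\sigma$ and the corners. By (5.7), this survives the limit $\kappa\to0$:
$$\nu=\lim_{\kappa\to0}\nu^\kappa_{\rm lin}\quad\text{away from countably many points of the side.} \tag{5.8}$$

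On a horizontal side, $|\hat m_{\rm lin}(q)|^2=|\hat u(q)|^2/((q-k)^2+\kappa^2)$, with $u$ restricted to $[a,b]$. So $\nu^\kappa_{\rm lin}$ is the Poisson regularization in $k$ of the Wigner measure. By (5.8), the sum of the measures $\nu_1^d$ over all strips is dominated by the Wigner measure of $u(t_1)$.

**Step 4 (The initial time).** We claim that $\nu_0$ dominates the Wigner measure $\mu_0$ of $r\mathbf 1_{[a,b]}$, even above the atoms of $\sigma$.

Fix $\kappa$. Outside a discrete set of $k$, the limit of $\Phi(0,b)$ is nonzero, so $\int_a^b\rho\,dx$ stays bounded. Choose $R'\to\infty$ with $R'\|r\|_\infty^2\to0$, and remove the $R'$-neighborhood of the soliton center from $[a,b]$. Each remaining component is either shorter than $R'$, or contains a point within $R'$ of its left end at which $\rho\to0$.

To the right of this point, Lemma 3.1 gives $\rho=2|m_{\rm lin}|^2+o(1)$ in $L^1$, where $m_{\rm lin}$ is computed from $r$. On the omitted pieces, $\int|m_{\rm lin}|^2\to0$. Fatou's lemma in $k$, followed by $\kappa\to0$, proves the claim.

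**Step 5 (Crossing an impurity).** On a vertical side, $m_{\rm lin}$ is obtained from $\zeta u-iu_x$ by a Fourier multiplier in time, of modulus $|\omega-\zeta^2|^{-1}$. The multipliers for $\zeta$ and $-\bar\zeta$ differ by a smooth unimodular factor, which does not affect the macroscopic limit. So we may use the same multiplier for both, and we denote its action by a tilde.

For $k>0$, the difference of the densities of $\nu^\kappa_{\rm lin}$ at $k$ and $-k$ is then $2k\kappa/\pi$ times
$$|\zeta\tilde u-i\tilde u_x|^2-|\bar\zeta\tilde u+i\tilde u_x|^2=4k\operatorname{Im}(\bar{\tilde u}\,\tilde u_x).$$
This is the same on both sides of the impurity, because $u$ is continuous and $u_x$ jumps by $\varepsilon u$.

By (5.8), the measures arriving at and departing from the impurity have the same image in the variables $(s,|k|)$, outside countably many times. Each exceptional time $s>0$ corresponds to a pencil. The lines $(s,k)$ and $(s,-k)$ are mirror images. Hence, on $s>0$, the diffuse parts of the arriving and departing measures have the same distribution of $|k|$.

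Now restrict (5.6) to the lines that do not leave the strip at $s=0$, and take diffuse parts. By Step 4,
$$\nu_1^d+(\nu_{\rm out}|_{s>0})^d\ge\mu_0+(\nu_{\rm in}|_{s>0})^d.$$
Integrate a nonnegative function of $|k|$ supported in $K$, and sum over the strips. The impurity terms cancel. Letting the function increase to $1$, we conclude by Step 3. ∎

## 6. The transmission law

**Proof of Theorem 2.2.** Fix $\delta=\min\{\delta_0,\varepsilon/8\}$ and a sequence $D\to\infty$. Let $M=2\kappa_0$. By the $H^1$ bound, the mass distribution at scale $D$ is tight for $t=O(D)$, and it does not change over times $o(D)$. We prove the following statement by induction on $j$.

$(\mathrm I_j)$ *There are times $\tau_j=O(D)$ and a phase $\theta_j$ such that $U_j=e^{i\theta_j}U_{\zeta_{j-1}}(t-\tau_j,x-x_j)$ and $z_j=u-U_j$ have these properties. We have $\|z_j\|_\infty\to0$ uniformly for bounded $t-\tau_j$. The Wigner measure of $z_j(\tau_j)$ at scale $D$ has mass $M-M(U_j)$, has no atom in position, and is diffuse when time is counted from $\tau_j$.*

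For $j=0$ take $\tau_0=x_0=y_0=0$ and $U_0=Q^{\zeta_0}$. Then $(\mathrm I_0)$ is clear. Assume $(\mathrm I_j)$, and choose $R_0$ such that $d(U_j(t),\zeta_j)\le\delta/2$ for $t\ge\tau_j+R_0$.

**Step 1 (No concentration).** Let $t_1-\tau_j\to\infty$. Suppose that $d(u,\zeta_j)\le\delta$ on $[\tau_j+R_0,t_1]$ and that $X(t_1)\le x_{j+1}$. We claim that
$$\mathfrak c(u(t_1))\le2\kappa_j. \tag{6.1}$$
Note that $t_1=O(D)$, so Lemma 7.2 gives (5.1) on this interval.

For bounded $t-\tau_j$, the function $z_j$ solves the linear free Schrödinger equation with a source that tends to zero in $H^{-1}$. So its Wigner measure at scale $D$ does not change. Choose $t_0$ with $t_0-\tau_j\to\infty$ so slowly that this still holds at $t_0$, that $\|z_j(t_0)\|_\infty\to0$, and that $t_0-\tau_j=o(t_1-\tau_j)$.

Then $u(t_0)$ is the sum of a soliton, of $z_j$, and of the radiation $r$ of $U_j$. By Proposition 4.3, $\|r\|_\infty\to0$. At any scale much larger than $t_0-\tau_j$, the Wigner measure of $r$ sits at the impurity, and its frequency distribution is atomless with mass $M(U_j)-2\kappa_j$. The positive frequencies belong to the strip on the right, and the negative ones to the strip on the left. A pencil contains at most one of these lines, so this measure is diffuse.

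Suppose first that $(t_1-\tau_j)/D$ has a positive limit. The Wigner measures of $z_j$ and $r$ at scale $D$ add, since their position marginals are mutually singular. Proposition 5.1 applies on $[t_0,t_1]$ and gives:
$$\text{the Wigner measure of }u(t_1)\text{ has a diffuse part of mass at least }M-2\kappa_j. \tag{6.2}$$
This part has no atom in position, so (6.1) follows.

Suppose next that $\ell=t_1-\tau_j=o(D)$. At scale $D$, the only atom of the mass distribution is at $y_j$, and it has mass $M(U_j)$. At scale $\ell$ around $x_j$, the sequence $z_j$ has zero Wigner measure. By Proposition 5.1, an amount $M(U_j)-2\kappa_j$ of that atom is diffuse at scale $\ell$. This again gives (6.1).

**Step 2 (Free flight).** Let $t_1$ be the first time after $\tau_j+R_0$ at which either $d(u,\zeta_j)=\delta$ or $X=x_{j+1}-R_1$. By $(\mathrm I_j)$, $t_1-\tau_j\to\infty$. By (3.7),
$$|\zeta(u(t_1))-\zeta_j|\le o(1)+Ce^{-cR_1}.$$
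Lemma 3.2(iii) and (6.1) give $\limsup d(u(t_1),\zeta_j)\le Ce^{-cR_1/4}$. For a large fixed $R_1$ this is less than $\delta$, so $X(t_1)=x_{j+1}-R_1$. If $j=n$, there is no next impurity and we take $R_1=0$.

The same argument gives $d(u(t),\zeta_j)\to0$ at any times of this flight at which $X(t)$ moves infinitely far from all impurities.

**Step 3 (The next collision).** Let $j<n$, and let $\tilde U$ be a locally uniform limit of $u(t_1+\cdot,x_{j+1}+\cdot)$. It solves the equation with one impurity. By (6.1), $M(\tilde U)\le2\kappa_j$. By Step 2 and (3.7), $d(\tilde U(t),\zeta_j)\le\delta$ for $t\le0$, and $\zeta(\tilde U(t))\to\zeta_j$ as $t\to-\infty$.

Lemma 4.1 identifies $\tilde U$ with $U_{\zeta_j}$, up to a time shift and a phase. This defines $\tau_{j+1}$ and $U_{j+1}$.

Since $t_1-\tau_j\ge cD$, statement (6.2) holds. The profile $U_{j+1}$ has mass $2\kappa_j$, so it and the diffuse part exhaust the total mass. No other concentration is possible for bounded $t-\tau_{j+1}$, and hence $\|z_{j+1}\|_\infty\to0$ there. The Wigner measure of $z_{j+1}$ is exactly the diffuse part in (6.2). This proves $(\mathrm I_{j+1})$.

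Finally, the distance to the relevant soliton is at most $\delta\le\varepsilon$ during the flights. During the collisions it is at most $C\varepsilon^{1/2}+o(1)$, by Theorem 2.1. Lemma 3.3 provides $X$ and $\theta$ on the whole interval. Every sequence $D\to\infty$ has a subsequence with these properties, so the theorem follows. ∎

**Proof of Theorem 2.3.** Extend $\bar\zeta$ to $[0,L']$ with $L'>L$, and let $\mathcal K$ be a compact neighborhood of its range. By (2.3) and the discrete Gronwall inequality,
$$|\zeta_j-\bar\zeta(\varepsilon^2j)|\lesssim\varepsilon^{1/2}\qquad\text{for }\varepsilon^2j\le L'.$$
By Doob's inequality, with probability at least $1-L\varepsilon$,
$$\sup_{y\le L\varepsilon^{-2}}\varepsilon^2\big|\#\{j:y_j<y\}-y\big|\le\varepsilon^{1/2}.$$
On this event, Theorem 2.2 gives the estimate.

In case 1, the energy $e(\bar\zeta)$ is negative and decreasing. Hence $\frac23\bar\kappa^3\ge-e(\zeta_0)$ and $\sqrt3\,\bar k<\bar\kappa\le\kappa_0$. By (2.1), $\bar k'$ is exponentially small in $1/\bar k$ as $\bar k\to0$. So $\bar k$ cannot vanish at finite $l$.

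In case 2, put $\alpha=\kappa/k$. For small $\alpha$, the spectrum (2.1) is concentrated where $q+k=O(\kappa)$, and (2.2) becomes
$$\frac{\kappa'}\kappa=-\frac{1+O(\alpha)}{4k^2},\qquad\frac{k'}k=\frac{O(\alpha)}{k^2}.$$
Thus $\alpha'\le-\alpha/(8k^2)$ and $|(\log k)'|\lesssim-\alpha'$. The solution is global, $\alpha\to0$, and $k$ has a positive limit. This gives the stated rate. ∎

## 7. Appendix

We collect the estimates for the flow that were used above.

**Lemma 7.1.** *(i) For an $H^1$ solution of (1.1), the map $x\mapsto u_x(\cdot,x)\in L^2_{\rm loc}(dt)$ is continuous away from the impurities. At $x_j$ it has one-sided limits, with jump $\varepsilon u(\cdot,x_j)$. If the impurities are at least two units apart, then for any time interval $I$,*
$$\|u_x(\cdot,x_j\pm)\|_{L^2(I)}\lesssim1+\|u\|_{L^2(I;H^1(|x-x_j|<1))}.$$

*(ii) For one impurity, the flow over times $|t|\le1$ is smooth in $(\varepsilon,u(0))$, for small $\varepsilon$. Its derivatives are bounded on bounded sets of $H^1$, and also on bounded sets of $L^2$. With datum $Q^\zeta(s)$, it differs from the free soliton by $O(\varepsilon e^{-c|s|})$, and from its first order expansion in $\varepsilon$ by $O(\varepsilon^2e^{-c|s|})$.*

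*Proof.* (i) We use the smoothing estimate of [14]: if $if_t+f_{xx}=G$, then
$$\|f_x\|_{L^\infty_xL^2_t}\lesssim\|f(0)\|_{H^{1/2}}+\|G\|_{L^1_xL^2_t}.$$
Apply it to a spatial cutoff of $u$. Continuity in $x$ follows by density. A source $\delta(x)g(t)$ contributes to $f_x$ a term whose Fourier transform in time is $\frac12\operatorname{sgn}(x)e^{i\sqrt\omega|x|}\hat g(\omega)$, with $\operatorname{Im}\sqrt\omega\ge0$. This gives the jump and the bound.

(ii) Let $\mathcal Du=\int_0^te^{i(t-s)\partial_x^2}\delta\,u(s,0)\,ds$. By the Strichartz estimates, $\mathcal D$ is bounded on $C_tL^2\cap L^4_tC_0$.

It is also bounded on $C_tH^1\cap C^1_tH^{-1}$. Indeed, functions in this space have traces $g=u(\cdot,0)\in H^{1/4}_t$, and Plancherel's theorem gives
$$\|\mathcal Du(t)\|_{H^1}\lesssim\|\mathbf 1_{[0,t]}g\|_{H^{1/4}}\lesssim\|g\|_{H^{1/4}}.$$
In either space, Duhamel's equation is polynomial in $(\varepsilon,u,\bar u)$, and its linearization in $u$ at $\varepsilon=0$ is boundedly invertible. The implicit function theorem gives smoothness. The last assertion follows because $\mathcal D$ applied to $Q^\zeta(s+\cdot)$ is $O(e^{-c|s|})$. ∎

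The next proof uses the virial method of [19], which was applied to a delta potential in [4].

**Lemma 7.2.** *Under Assumption A, suppose that $|u|\le\varepsilon/8+Ce^{-c|x-X(t)|}$ and $\dot X\ge c$ on a time interval of length $O(D)$. Then (5.1) holds on this interval, with a constant independent of $D$.*

*Proof.* Translate so that $x_j=0$. Put $z=e^{-\varepsilon|x|/4}$, $f=zu$ and $a=\chi(x/D)\int_0^xz^2$. Here $\chi=1$ near $0$, and its support excludes the other impurities. For a smooth potential $V$,
$$\frac d{dt}\operatorname{Im}\int a\bar uu_x=\int\big(2a'|u_x|^2+a''\operatorname{Re}\bar uu_x-a'|u|^4\big)+\int V(a|u|^2)_x.$$
Let $V$ approximate the impurities. Since $a(0)=0$, the last term tends to $\varepsilon|u(t,0)|^2$. After an integration by parts we obtain
$$\frac d{dt}\operatorname{Im}\int a\bar uu_x=2\|f_x\|_2^2+\frac\varepsilon2|u(t,0)|^2-P+O(1/D),\qquad P=\int z^{-2}|f|^4.$$
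Integrating $z^{-2}$ by parts on each half-line gives
$$P\le\frac8\varepsilon\int z|u|^3|f_x|\le P^{1/2}\|f_x\|_2+C_\varepsilon e^{-c_\varepsilon|X|}.$$
Hence $P\le\|f_x\|_2^2+C_\varepsilon e^{-c_\varepsilon|X|}$. Integrating in time bounds $\int(\|f_x\|_2^2+|u(t,0)|^2)dt$. Now apply Lemma 7.1(i). ∎

The last lemma is a variant of the theorem of Masaki, Murphy and Segata [20], in which the derivative of the datum need not be small.

**Lemma 7.3.** *Let $w$ be an $H^1$ solution with one impurity of strength one at $0$, and suppose that $\|(1+|x|)w(0)\|_2$ is sufficiently small. Then $\|w(t)\|_\infty\to0$ as $t\to\infty$. The Wigner measures of $w(t)$ at scale $t$ are atomless and carried by $\{y=2k\}$.*

*Proof.* Rescale time so that $iw_t=Hw-|w|^2w$, with $H=-\frac12\partial_x^2+\frac12\delta$. Let $f(t)$ be the distorted Fourier transform of $e^{itH}w(t)$. We use the following facts from [20, Sections 2–4].

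We have $f(t,0)=0$ and $\|f(0)\|_{H^1}\lesssim\|(1+|x|)w(0)\|_2$. There are unitary operators $V=V(t)$ such that
$$w(t,x)=(it)^{-1/2}e^{ix^2/2t}(Vf)(x/t),\qquad if_t=-t^{-1}V^{-1}(|Vf|^2Vf).$$
Put $B=\|f\|_\infty+t^{-1/4}\|f\|_{H^1}$. For all $t>0$,
$$\|Vf\|_{H^1}\lesssim\|f\|_{H^1},\quad\|Vf\|_\infty\lesssim B,\quad|(Vf)(0)|\lesssim t^{-1/4}\|f\|_{H^1},\quad\|V^{-1}g\|_{H^1}\lesssim\|g\|_{H^1}+t^{1/2}|g(0)|.$$
For $t\ge1$, the vector $\vec f=(f(\xi),f(-\xi))$ solves $i\vec f_t=\mathcal H\vec f+O(t^{-5/4}B^2\|f\|_{H^1})$ in $L^\infty$, with a Hermitian matrix $\mathcal H(t,\xi)$.

For $t\le1$, these bounds give $\|f_t\|_{H^1}\lesssim\|w\|_\infty^2\|f\|_{H^1}$. The Strichartz estimates bound $\int_0^1\|w\|_\infty^2dt$ in terms of the mass alone. So $\|f(1)\|_{H^1}$ is small.

For $t\ge1$ they give
$$\|f_t\|_{H^1}\lesssim t^{-1}B^2\|f\|_{H^1}+t^{-5/4}\|f\|_{H^1}^3.$$
Together with the equation for $\vec f$, a continuity argument shows that $\|f\|_\infty+t^{-1/16}\|f\|_{H^1}$ stays small.

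Hence $\|w\|_\infty\lesssim t^{-1/2}$ and $\|(x+it\partial_x)w\|_2\lesssim t^{1/16}$. The second bound gives the support property. For $G\in C_0$, the operator $G(H)-G(-\frac12\partial_x^2)$ is compact, and $w(t)\rightharpoonup0$. So the bound on $\|f\|_\infty$ excludes atoms in $|k|$. ∎
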